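\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Ex{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\one{\mathbf{1}}
\newcommand\Tk{\mathsf{T}}
\renewcommand\Im{\operatorname{Im}}

\title{Absence of Localization, at All Frequencies and All Disorders, for the Foldy-Lax System of a Random Cluster of Small Resonant Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Foldy-Lax system of an infinite random cluster of small resonant bodies in $\R^3$, in the Rayleigh limit where the bodies interact through the static dipolar kernel, of order $|x|^{-3}$. Anderson (1958) and Levitov (1989) predicted that this interaction prevents localization, however strong the disorder. We prove that, almost surely, every eigenfunction $\psi$ satisfies
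\[
\sum_a (1+|z_a|)^{2s}\,|\psi(a)|^2=\infty\qquad\text{for every } s>0,
\]
where the $z_a$ are the positions of the dipoles. This holds at all frequencies, for any stationary ergodic cluster with a minimum distance, and for independent resonance frequencies with any probability density. It follows that every initial state spreads, and that only a vanishing fraction of the eigenvectors of a large finite cluster have a bounded moment. We also prove a power-law lower bound on the spreading in every part of the spectrum. The decay exponent $3$ is sharp. Square summable eigenfunctions without any moment are not excluded.

The proof compares two estimates of the resolvent. At a complex frequency, commutator estimates show that a positive fraction of the pairs of dipoles at distance $R$ are coupled with strength $R^{-3}$. At a real frequency, the presence of localized eigenfunctions forces almost all of these couplings below $R^{-3-s/2}$. Subharmonicity makes the two estimates incompatible.
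\end{abstract}

\section{Introduction and main results}

Let $(z_i)$ be the locations of small bodies in $\R^3$, at mutual distances at least $\delta>0$. The Foldy-Lax approximation replaces these bodies by point dipoles, coupled through the dyadic Green's function $\Pi_k=k^2\Phi_kI+\nabla\nabla\Phi_k$, where $\Phi_k(x)=e^{ik|x|}/(4\pi|x|)$. It was justified for perfect conductors of arbitrary shapes by Bouzekri and Sini \cite{BS}. In the Rayleigh limit $k\to0$, the electric and the magnetic dipoles decouple, and each family solves a system of the form
\begin{equation}\label{FL}
\mathcal B_i=\mathcal T_i\Bigl(F_i-\sum_{j\ne i}\Tk(z_i-z_j)\mathcal B_j\Bigr),\qquad
\Tk(x):=-\Pi_0(x)=\frac{1}{4\pi|x|^3}\Bigl(I-3\frac{xx^T}{|x|^2}\Bigr).
\end{equation}
Here $F_i$ is the incident field and $\mathcal T_i$ is the polarization tensor of the body $i$.

We consider resonant bodies, described by the usual Lorentz model. Each body has one, two or three \emph{modes}. A mode $a$ has the position $z_a$ of its body, a dipole vector $d_a\in\R^3$ and a squared resonance frequency $v_a$. At the squared frequency $\lambda$ we have $\mathcal T_i=\sum_a d_ad_a^T/(v_a-\lambda)$, the sum running over the modes of the body $i$. With $\mathcal B_i=\sum_ap(a)d_a$, the system \eqref{FL} becomes $(H-\lambda)p=(d_a\cdot F(z_a))_a$, where
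\begin{equation}\label{H}
H=T+\operatorname{diag}(v_a),\qquad T_{ab}=d_a\cdot\Tk(z_a-z_b)d_b+T'_{ab},\qquad \Tk(0):=0.
\end{equation}
In \eqref{FL} we have $T'=0$. We allow this additional term in order to include arbitrary corrections of shorter range. We set $D_{ab}:=(1+|z_a-z_b|^2)^{1/2}$ and make the following assumptions.
\begin{itemize}
\item[(H1)] We have $0<|d_a|\le1$. The matrix $T'$ is real and symmetric, and $|T'_{ab}|\le C_0D_{ab}^{-3-\gamma}$. The positive constants $\delta,C_0,\gamma$ are deterministic.
\item[(H2)] The \emph{geometry} $\bigl((z_a,d_a)_a,T'\bigr)$ is random and not empty. Its law is invariant and ergodic under the translations of $\R^3$.
\item[(H3)] Given the geometry, the $v_a$ are independent and have a common probability density $\rho$.
\end{itemize}
Periodic arrays, shifted at random, and amorphous hard-core clusters are both covered. The vectors $d_a$ may be parallel, form frames or be random. No regularity, positivity or moment condition is imposed on $\rho$.

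The operator $T$ is bounded (Lemma \ref{bounded}), so $H$ is self-adjoint on the space $\ell^2$ of square summable functions of the modes. We denote by $e_a$ the canonical basis, by $\mu_a$ the spectral measure of $e_a$, and we put $G(\zeta):=(H-\zeta)^{-1}$ and $Q_R:=[-R,R)^3$. Localization is measured by the norms
\[
\|u\|_{s,a}^2:=\sum_bD_{ab}^{2s}\,|u(b)|^2 .
\]
The space $\ell^2_s$ on which such a norm is finite does not depend on $a$. For an interval $J$ and $\eta>0$, we define
\begin{equation}\label{M}
M_{s,a,J}(\eta):=\frac\eta\pi\int_J\|G(\lambda+i\eta)e_a\|_{s,a}^2\,d\lambda .
\end{equation}
By Plancherel's theorem, $M_{s,a,\R}(\eta)=2\eta\int_0^\infty e^{-2\eta t}\|e^{-itH}e_a\|^2_{s,a}\,dt$. Thus \eqref{M} is the contribution of the frequencies in $J$ to the moment of order $2s$ at times of order $1/\eta$. Our main result is the following.

\begin{theorem}\label{main}
Assume (H1)--(H3).
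\begin{enumerate}
\item Almost surely, $H$ has no eigenfunction in $\ell^2_s$ for any $s>0$.
\item Almost surely, for every nonzero $\phi\in\ell^2$, every $s>0$ and every mode $a$,
\[
\lim_{\tau\to\infty}\frac1\tau\int_0^\tau\|e^{-itH}\phi\|_{s,a}^2\,dt=\infty .
\]
\item Let $0<s\le1$. Almost surely, for every mode $a$ and every open interval $J$ with $\mu_a(J)>0$,
\[
\limsup_{\eta\to0}\ \eta^{s^2/150}\,M_{s,a,J}(\eta)=\infty .
\]
\item Let $H_R$ be the restriction of $H$ to the modes in $Q_R$, and let $s,N>0$. Let $\mathcal N_R$ be the largest number of orthonormal eigenvectors $\psi$ of $H_R$ such that $\min_a\|\psi\|_{s,a}\le N$. Then $R^{-3}\,\Ex\,\mathcal N_R\to0$ as $R\to\infty$.
\end{enumerate}
\end{theorem}

Part 1 excludes exponential decay, and also any bound $|\psi(a)|\le C|z_a|^{-3/2-\varepsilon}$ at infinity. The exponent in part 3 is not optimized. The theorem bears on two subjects.

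\begin{enumerate}
\item The first is multiple scattering by dense clusters. The analysis of \cite{BS}, for $m$ bodies of size $\epsilon$, requires $(\ln m)\,\epsilon^3/\delta^3$ to be small. The logarithm is the sum of $|x|^{-3}$ over the cluster, and it was later removed in \cite{BS2}. In both works the algebraic system is inverted under a smallness condition. For \eqref{H}, this corresponds to $\inf_a|v_a-\lambda|>\|T\|$, which places $\lambda$ outside the spectrum. Resonant metamaterials operate near or inside the spectrum (see \cite{CGS} for recent Foldy-Lax approximations of resonant clusters). There the basic question is whether disorder confines the response to a few bodies.

Stockman, Faleev and Bergman \cite{SFB} argued that a localized plasmon cannot carry a dipole moment. Skipetrov and Sokolov \cite{SS} found numerically that point scatterers do not localize light, and attributed this to their near fields. The wish to suppress these fields motivated the simulations with overlapping conductors in \cite{Y}. Theorem \ref{main} shows that the near field by itself forbids the confinement of any eigenfunction.

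\item The second is the theory of random operators. Anderson \cite{A} required the interaction to decay faster than $|x|^{-3}$, and Levitov \cite{L} argued that dipolar excitations in three dimensions are never localized. If the hopping on $\mathbb Z^3$ is $O(|x|^{-\alpha})$ with $\alpha>3$, the fractional moment method of Aizenman and Molchanov \cite{AM} gives, at strong disorder, a complete set of eigenfunctions in $\ell^2_s$ for some $s>0$. So the exponent $3$ is sharp.

As an example, take one mode at each point of $\mathbb Z^3$, let $T'$ be the adjacency matrix, and let all the $d_a$ be equal to one small vector. Then Theorem \ref{main} says that an arbitrarily weak dipolar term destroys every exponentially localized state of the Anderson model, at any disorder.
\end{enumerate}

The physical argument counts resonances. A mode at distance $R$ resonates with a given state with probability of order $R^{-3}$, and the sum of these probabilities diverges. This presumes that the other dipoles do not screen the interaction. The point is a serious one: for some non-random hoppings with even slower decay, screening is found to restore power-law localization \cite{DKSS}. Our main contribution is to rule out screening, with no small parameter. We do so at a complex frequency, where a bound can be proved for each fixed cluster, and we then use analyticity to return to the real axis.

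The result has three restrictions. First, we do not reach $s=0$, that is, we do not prove that the spectrum is purely continuous. The gain of a power of $R$ is needed in Section \ref{sec4} to absorb the exceptional frequencies. Second, retardation is neglected, so the theorem says nothing about the full Maxwell system at distances beyond the wavelength. Third, each mode must be detuned independently, which excludes identical or exactly isotropic bodies.

The closest rigorous works are those of Aizenman and Warzel. They proved delocalization by resonances on trees \cite{AW1}, and gave a general criterion which requires a lower bound on the tunneling amplitudes \cite{AW2}. Section \ref{sec3} is a weighted version of their idea. It also uses the spectral averaging of Simon and Wolff \cite{SW} and a rank-one argument in the style of Jak\v si\'c and Last \cite{JL}. The use of subharmonicity for lower bounds goes back to Herman \cite{He}, and the Schatten bound on commutators in Lemma \ref{HS} is an elementary case of a theme of Janson and Wolff \cite{JW}. Delocalization is known near the Landau levels in two dimensions \cite{GKS}, and it has been announced for the Anderson model at weak disorder on an interval of energies \cite{O}. For localization in resonator crystals with long-range interactions, see \cite{AFJQU}. We know of no earlier proof, for dipolar interactions, that localization fails throughout the spectrum at arbitrary disorder.

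Section \ref{sec2} contains the estimate at complex frequencies and Section \ref{sec3} the estimate at real ones. They are compared in Section \ref{sec4}. The four parts of Theorem \ref{main} are deduced in Section \ref{sec5}.

\section{An a priori estimate of the resolvent at complex frequencies}\label{sec2}

\subsection{Preliminaries}

The constants $C,c>0$ are deterministic, unless stated otherwise, and do not depend on $R$ or $r$. A ball of radius $r\ge1$ contains at most $Cr^3$ modes, and $|T_{ab}|\le CD_{ab}^{-3}$. Comparing sums with integrals, we get
\begin{equation}\label{sums}
\sum_{b:\,|z_b-z_a|\ge r}D_{ab}^{-6}\le Cr^{-3},\qquad \sum_cD_{ac}^{-2}D_{cb}^{-2}\le CD_{ab}^{-1}.
\end{equation}
Since $D_{ac}\le2D_{ab}D_{bc}$, we also have
\begin{equation}\label{peetre}
\|u\|_{s,a}\le2D_{ab}^s\,\|u\|_{s,b},\qquad 0<s\le1 .
\end{equation}
A function on $\R^3$ acts on $\ell^2$ by multiplication by its values at the points $z_a$. As $H$ is real, $G_{ab}=G_{ba}$.

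\begin{lemma}\label{bounded}
The operator $T$ is bounded on $\ell^2$ and on $\ell^4$, with deterministic bounds.
\end{lemma}

\begin{proof}
We use the mean value property, as in \cite[Section 4]{BS}. Let $B_a$ be the ball of radius $\delta/2$ centered at $z_a$, and put $\mathcal Jf:=\sum_af(a)d_a\one_{B_a}/|B_a|$. The Fourier multiplier $\Gamma$ with symbol $\xi\xi^T/|\xi|^2$ is bounded on $L^2$ and $L^4$, see \cite{St}, and its kernel off the diagonal is $\Tk$. Since $\Tk$ is harmonic away from $0$, we have $(\mathcal J^*\Gamma\mathcal J)_{ab}=d_a\cdot\Tk(z_a-z_b)d_b$ whenever $z_a\ne z_b$. The other entries of $\mathcal J^*\Gamma\mathcal J$ form a bounded block diagonal matrix. Finally, the rows and columns of $T'$ are uniformly summable.
\end{proof}

We label the modes by a measurable rule which depends only on the geometry, and we write $\Ex_0$ for the expectation with the geometry fixed. Independent marking preserves stationarity and ergodicity. We call a random set of modes \emph{covariant} if it is selected by a rule which commutes with translations. Its \emph{density} is its expected number of elements per unit volume. We use two standard facts.
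\begin{itemize}
\item[(E1)] A covariant set which is nonempty with positive probability has positive density. Its number of elements in $x+Q_R$, divided by $|Q_R|$, converges in probability to this density as $R\to\infty$, uniformly in $x$.
\item[(E2)] If covariant sets decrease almost surely to the empty set, then their densities tend to $0$.
\end{itemize}
If $\mathcal S$ has positive density, there is a deterministic $d^*\ne0$ such that
\begin{equation}\label{Stheta}
\mathcal S_\theta:=\{b\in\mathcal S:\ |d_b-d^*|\le\theta\}\quad\text{has positive density for every }\theta>0 .
\end{equation}
Indeed, any nonzero point of the support of the distribution of the vectors $d_b$, $b\in\mathcal S$, will do.

\begin{lemma}\label{neighbor}
Let $\mathcal S$ be a covariant set of positive density. Almost surely, for every mode $c$ there is a mode $b\in\mathcal S$ with $b\ne c$ and $T_{bc}\ne0$.
\end{lemma}

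\begin{proof}
For $d\ne0$, the function $x\mapsto d^*\cdot\Tk(x)d$ does not vanish identically. To see this, take $x\perp d$ if $d\cdot d^*\ne0$, and $x=d+d^*$ otherwise. So $d^*\cdot\Tk(x)d_c\ne0$ for some rational $x\neq0$. By (E1), almost surely, for all rational $x$ and $\theta>0$, the set $\mathcal S_\theta$ has an element $b$ in $Rx+Q_{\theta R}$ for arbitrarily large $R$. If $\theta$ is small and $R$ is large, then $R^3T_{bc}$ is close to $d^*\cdot\Tk(x)d_c$.
\end{proof}

Let $P_\zeta(d\lambda):=\pi^{-1}\Im\zeta\,|\lambda-\zeta|^{-2}d\lambda$ be the harmonic measure of the upper half plane. When $\eta=0$, the symbol $G_{ab}(\lambda+i\eta)$ stands for the limit as $\eta\downarrow0$.

\begin{lemma}\label{boundary}
For almost every $\lambda$, the limit $G_{ab}(\lambda+i0)$ exists and is finite, and it is nonzero if $a=b$ or $T_{ab}\ne0$. Moreover, for $\Im\zeta>0$, $\eta\ge0$ and $0<\tau<1$,
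\begin{equation}\label{twoconst}
\log|G_{ab}(\zeta+i\eta)|\le C(\Im\zeta)^{-1/2}+P_\zeta\bigl\{\lambda:\ |G_{ab}(\lambda+i\eta)|\le\tau\bigr\}\,\log\tau .
\end{equation}
\end{lemma}

\begin{proof}
Put $F:=G_{ab}(\cdot+i\eta)$. By polarization, $F$ is the difference of two analytic functions $h$ with $\Im h\ge0$ and $|h(\zeta)|\le1/\Im\zeta$. Since $|h|^{1/2}\le\sqrt2\operatorname{Re}\sqrt{-ih}$, the function $|F|^{1/2}$ has a harmonic majorant bounded by $C(\Im\zeta)^{-1/2}$. After a conformal map to the disc, $F$ therefore belongs to the Hardy space $H^{1/2}$. By \cite[Chapter 2]{Du}, $F$ has finite boundary values almost everywhere, they are nonzero almost everywhere unless $F\equiv0$, and $\log|F(\zeta)|\le\int\log|F|\,dP_\zeta$. As $\int\log^+|F|\,dP_\zeta\le2\int|F|^{1/2}dP_\zeta\le C(\Im\zeta)^{-1/2}$, we obtain \eqref{twoconst}.

Clearly $G_{aa}\not\equiv0$. For $a\ne b$, we have $(v_a-\zeta)G_{ab}=-(TG)_{ab}$, and $-iy\,(TG(iy))_{ab}\to T_{ab}$ as $y\to\infty$. So $G_{ab}\not\equiv0$ if $T_{ab}\ne0$.
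\end{proof}

\subsection{A lower bound on the coupling of distant modes}

For an integer $K\ge10$, we set
\[
\mathcal P_R:=\{(a,b):\ z_a,z_b\in Q_{KR},\ |z_a-z_b|\ge R/K\}.
\]

\begin{proposition}\label{lower}
Let $\mathcal K$ be a compact subset of the upper half plane. There exist $K$, $c>0$ and events $\Omega_R$ with $\Prob(\Omega_R)\to1$ such that, on $\Omega_R$ and for every $\zeta\in\mathcal K$, at least $cR^6$ pairs $(a,b)\in\mathcal P_R$ satisfy
\[
|G_{ab}(\zeta)|\ge cR^{-3}.
\]
\end{proposition}

To prove it, we first need an upper bound of the same order in mean square. We denote by $\|\cdot\|_{S^q}$ the Schatten norms.

\begin{lemma}\label{HS}
Let $A$ be a cube of side $r\ge1$ and $A^*$ the concentric cube of side $3r$. Then
\[
\sum_{z_a\in A}\ \sum_{z_b\notin A^*}|G_{ab}(\zeta)|^2\le C,
\]
where $C$ depends on $\zeta$ only through a lower bound on $\Im\zeta$.
\end{lemma}

\begin{proof}
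For $0\le j\le4$, let $A_j$ be the concentric cube of side $(1+j/2)r$ and let $E_j:=\one_{A_j}$. Put $E':=1-E_4$. For $j\in\{0,2\}$, choose a cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $A_j$, vanishing outside $A_{j+1}$, and with Lipschitz constant $C/r$. Then
\begin{equation}\label{comm}
E_jGE'=E_j[\chi,G]E'=E_jG[T,\chi]GE' .
\end{equation}
We write $[T,\chi]=X+Y$ with $X:=E_{j+2}[T,\chi]E_{j+2}$. A nonzero entry of $Y$ has one index in $A_{j+1}$ and the other outside $A_{j+2}$. Hence $\|Y\|_{S^2}\le C$ by \eqref{sums}. The entries of $X$ are bounded by $Cr^{-1}D_{ab}^{-2}$, so \eqref{sums} gives
\[
\|X\|_{S^4}^4=\|X^*X\|_{S^2}^2\le Cr^{-4}\sum_{z_a,z_b\in A_4}D_{ab}^{-2}\le C .
\]
We insert this in \eqref{comm} and use $\|G\|\le1/\Im\zeta$. For $j=2$ we get $\|E_2GE'\|_{S^4}\le C$. For $j=0$, H\"older's inequality then gives $\|E_0GE'\|_{S^2}\le C\|X\|_{S^4}\|E_2GE'\|_{S^4}+C\le C$.
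\end{proof}

By stationarity, the lemma implies $\Ex\sum_{z_a\in Q_1}\sum_{|z_b-z_a|>r}|G_{ab}|^2\le Cr^{-3}$. In particular, the quantity \eqref{M} is almost surely finite when $J$ is bounded and $s<3/2$.

\begin{proof}[Proof of Proposition \ref{lower}]
Let $\mathcal S:=\{a:|v_a|\le L\}$, with $L$ so large that this set has positive density, and let $d^*$ be as in \eqref{Stheta}. Choose a unit vector $n\perp d^*$, so that $d^*\cdot\Tk(n)d^*>0$. Let $f$ and $g$ be the indicator vectors of the elements of $\mathcal S_\theta$ located in $Q_{\theta R}$ and in $Rn+Q_{\theta R}$, respectively. If $\theta<1/10$ is small enough and $R$ is large, then $T_{ab}\ge cR^{-3}$ for all $a\in\operatorname{supp}f$ and $b\in\operatorname{supp}g$. By (E1), there is $c_1>0$ such that the event $\Omega_R:=\{f^TTg\ge c_1R^3\}$ has probability tending to $1$.

Let $\chi$ be a compactly supported cutoff with values in $[0,1]$, equal to $1$ on $\operatorname{supp}f$ and to $0$ on $\operatorname{supp}g$, with Lipschitz constant $C/R$. Put $\tilde f:=(H-\zeta)f$ and $\tilde g:=(H-\zeta)g$. On $\Omega_R$,
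\begin{equation}\label{flux}
|\tilde f^T[\chi,G]\tilde g|=|f^T[\chi,T]g|=f^TTg\ge c_1R^3 .
\end{equation}
By Lemma \ref{bounded} and the decay of $T$, we have
\[
\|\tilde f\|_2\le CR^{3/2},\qquad\|\tilde f\|_4\le CR^{3/4},\qquad\|(1-\one_{Q_{KR}})\tilde f\|_2\le CK^{-3/2}R^{3/2},
\]
and the same bounds hold for $\tilde g$. Here $C$ does not depend on $K$. Replacing $\tilde f$ and $\tilde g$ by their restrictions to $Q_{KR}$ thus changes the left hand side of \eqref{flux} by at most $CK^{-3/2}R^3$.

We divide $Q_{KR}$ into cubes of side $R/K$. If two such cubes $A,B$ are equal or adjacent, we subtract a constant from $\chi$ and get $\|\one_A[\chi,G]\one_B\|\le C/K$. Together, these pairs of cubes contribute at most $CK^{-1}R^3$. Let $\mathcal P'\subset\mathcal P_R$ be the set of pairs of modes lying in the remaining pairs of cubes. We now fix $K$ so large that
\begin{equation}\label{far}
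\sum_{(a,b)\in\mathcal P'}|\tilde f(a)|\,|G_{ab}|\,|\tilde g(b)|\ge\tfrac12c_1R^3 .
\end{equation}
From here on the constants depend on $K$. The $\ell^1$ norms of $\tilde f$ and $\tilde g$ on $Q_{KR}$ are at most $CR^3$. Hence, for a small $c_2>0$, the pairs with $|G_{ab}|<c_2R^{-3}$ contribute at most $c_1R^3/4$ to \eqref{far}. Let $\nu$ be the number of the other pairs. Lemma \ref{HS} gives $\sum_{\mathcal P'}|G_{ab}|^2\le C$. By H\"older's inequality,
\[
\tfrac14c_1R^3\le\|\tilde f\|_4\|\tilde g\|_4\Bigl(\sum_{\mathcal P'}|G_{ab}|^2\Bigr)^{1/2}\nu^{1/4}\le CR^{3/2}\nu^{1/4}.
\]
Therefore $\nu\ge cR^6$.
\end{proof}

\section{Counting the resonances at a real frequency}\label{sec3}

We fix $0<s\le1$. We call $\lambda\in\R$ \emph{generic} if, almost surely, all the limits $G_{ab}(\lambda+i0)$ exist and are finite, and are nonzero when $a=b$ or $T_{ab}\ne0$. By Lemma \ref{boundary} and Fubini's theorem, almost every $\lambda$ is generic. For such a $\lambda$ and $\eta\ge0$, we put
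\[
u_a(b):=G_{ba}(\lambda+i\eta),\qquad\psi_a:=\frac{u_a}{u_a(a)},\qquad\sigma_a:=v_a-\frac1{u_a(a)},
\]
and we write $\sigma_a^0$ for the value of $\sigma_a$ at $\eta=0$. For $\eta>0$, the vector $\psi_a$ is the unique $\ell^2$ solution of $(H-\lambda-i\eta)\psi=0$ away from $a$ with $\psi(a)=1$. It follows that $\psi_a$ and $\sigma_a$ do not depend on $v_a$. Differentiating $G_{aa}$ gives
\begin{equation}\label{deriv}
|\partial_\eta\sigma_a|\le\|\psi_a\|_2^2 .
\end{equation}
Suppose that one value $v_c$ is replaced by $v_c'=v_c+t$, and mark the new quantities with a prime. The resolvent identity yields
\begin{gather}
u_a'=u_a-q\,u_a(c)\,u_c,\qquad q:=\frac{t}{1+t\,u_c(c)},\label{rank1}\\
u_a'(c)=\frac{\psi_c(a)}{v_c'-\sigma_c},\qquad u_a'=u_a+\bigl(u_a'(c)-u_a(c)\bigr)\psi_c .\label{rank2}
\end{gather}
These identities persist at $\eta=0$ as long as the denominators do not vanish.

We treat two cases together. The first serves for part 1 of Theorem \ref{main} and the second for part 3.
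\begin{itemize}
\item[(A)] The only \emph{admissible} value is $\eta=0$. We set $\kappa:=1$ and $\eta_R:=0$.
\item[(B)] The admissible values are $0<\eta\le1$. We set $\kappa:=\eta^{-s/40}$ and $\eta_R:=R^{-3}$.
\end{itemize}
For an integer $N\ge1$, let
\[
\mathcal L_N:=\Bigl\{\sigma\in\R:\ \int_{\varepsilon/2<|v-\sigma|\le\varepsilon}\rho(v)\,dv\ge\frac\varepsilon N\ \text{ for all }0<\varepsilon\le\frac1N\Bigr\},\qquad\mathcal L:=\bigcup_N\mathcal L_N .
\]
By Lebesgue's differentiation theorem, $v_a\in\mathcal L$ almost surely. We say that a mode $a$ is
\begin{itemize}
\item \emph{$N$-confined} if $\|u_a\|_{s,a}\le N\kappa$ for all admissible $\eta\le1/N$;
\item \emph{$N$-tunable} if it is $N$-confined, $\sigma_a^0\in\mathcal L_N$, and $1/N\le|u_a(a)|\le N$ for $0\le\eta\le1/N$.
\end{itemize}
Both properties persist when $N$ increases. A mode is \emph{confined}, or \emph{tunable}, if it is so for some $N$. Thus a tunable mode is a confined mode which can be brought to resonance by a possible value of $v_a$.

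\begin{proposition}\label{upper}
In either case, let $\lambda$ be generic and suppose that a tunable mode exists with positive probability. Then, for every $K$, the number $n_R(\lambda)$ of pairs $(a,b)\in\mathcal P_R$ with $|G_{ab}(\lambda+i\eta_R)|>R^{-3-s/2}$ satisfies
\[
\Ex\,n_R(\lambda)=o(R^6)\qquad\text{as }R\to\infty .
\]
\end{proposition}

The proof rests on two lemmas. The first turns a weighted $\ell^2$ bound into a weighted $\ell^1$ bound on the tunable modes. The second allows us to pass from the tunable modes to all the others.

\begin{lemma}\label{count}
Let $\eta=\eta_R\le1/N$ and
\[
Y^N_{ab}:=D_{ab}^s\,|u_a(b)|\ \one\bigl\{b\text{ is $N$-tunable and }\|u_a\|_{s,a}\le N\kappa^2\bigr\}.
\]
Then, for every $a$, we have $\sum_{z_b\in Q_{2KR}}\Ex_0Y^N_{ab}\le C_N\kappa^5$.
\end{lemma}

\begin{proof}
The term $b=a$ is at most $N\kappa^2$. Let $b\ne a$, and work on the event appearing in $Y^N_{ab}$. There $\|\psi_b\|_{s,b}\le N^2\kappa$. Hence
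\[
\varepsilon:=\frac{D_{ab}^s|\psi_b(a)|}{N^3\kappa}\le\frac1N,\qquad Y^N_{ab}=D_{ab}^s|\psi_b(a)|\,|u_b(b)|\le N^4\kappa\,\varepsilon .
\]
Integrating \eqref{deriv}, we get $|\sigma_b-\sigma_b^0|\le2N^4\eta\kappa^2$. Since $\eta R^3\le1$, the terms with $\varepsilon\le8N^4\eta\kappa^2$ contribute at most $C_N\kappa^3$ to the sum.

Suppose now that $\varepsilon>8N^4\eta\kappa^2$, and replace $v_b$ by an independent copy $v_b'$. With conditional probability at least $\varepsilon/N$ we have $\varepsilon/2<|v_b'-\sigma_b^0|\le\varepsilon$, and then $\varepsilon/4\le|v_b'-\sigma_b|\le2\varepsilon$. In that case \eqref{rank2} and \eqref{peetre} give
\[
\tfrac12N^3\kappa\le D_{ab}^s|u_a'(b)|\le4N^3\kappa,\qquad
\|u_a'\|_{s,a}\le N\kappa^2+(4N^3\kappa+N\kappa^2)\,2N^2\kappa\le N_1\kappa^3,
\]
where $N_1:=11N^5$. So the new configuration belongs to the event
\[
\mathcal E_b:=\bigl\{D_{ab}^s|u_a(b)|\ge\kappa/2,\ \ \|u_a\|_{s,a}\le N_1\kappa^3\bigr\}.
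\]
Given the geometry, the new configuration has the same law as the old one. Therefore
\[
\Ex_0\bigl[Y^N_{ab}\,\one\{\varepsilon>8N^4\eta\kappa^2\}\bigr]\le N^5\kappa\ \Ex_0\one_{\mathcal E_b}.
\]
By the definition of $\|u_a\|_{s,a}$, at most $4N_1^2\kappa^4$ of the events $\mathcal E_b$ occur at the same time. Summing over $b$ ends the proof.
\end{proof}

We call a mode $c$ \emph{$N$-regular} if it is $N$-confined and there is an $N$-tunable mode $b\ne c$, with $|z_b-z_c|\le N$, which has the following property. When $v_c$ is replaced by an independent copy, then, with conditional probability at least $1/N$, the mode $b$ is still $N$-tunable and the number $q$ of \eqref{rank1} satisfies
\begin{equation}\label{q}
|q|\le N,\qquad|q\,u_c(b)|\ge1/N\qquad\text{for }0\le\eta\le1/N .
\end{equation}
The $N$-regular modes form a covariant set which increases with $N$.

\begin{lemma}\label{regular}
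Under the assumptions of Proposition \ref{upper}, almost surely every mode is $N$-regular for some $N$.
\end{lemma}

\begin{proof}
By (E1), the tunable modes have positive density. By Lemma \ref{neighbor}, for each $c$ there is a tunable $b\ne c$ with $T_{bc}\ne0$. In particular $u_c(b)$ has a nonzero limit as $\eta\to0$.

Fix the labels $b$ and $c$. Almost surely on the event that $b$ is tunable, this event has positive conditional probability given everything but $v_c$. So $b$ remains tunable for a set of values $v_c'=v_c+t$ of positive probability. As $\rho$ is a density, we may discard the value $t=0$ and the value of $t$ for which $1+t\,u_c(c)$ vanishes at $\eta=0$. For each remaining value, $q$ and $q\,u_c(b)$ have finite nonzero limits as $\eta\to0$. By \eqref{rank1},
\[
u_b-u_b'=q\,u_c(b)\,u_c .
\]
Since $b$ is confined in both configurations, $c$ is confined. Moreover, for each remaining value and all large $N$, the mode $b$ is $N$-tunable in both configurations and \eqref{q} holds. By monotone convergence, the conditional probability of this exceeds $1/N$ for large $N$.
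\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Fix $N$, put $N_2:=3N^3$, and take $R$ large and $\eta=\eta_R$. Let $a$ and $c$ be $N$-regular, and let $b$ be a mode associated with $c$ in the definition. Replace $v_c$ by an independent copy. On an event of conditional probability at least $1/N$, the mode $b$ is $N$-tunable in both configurations and, by \eqref{rank1}, \eqref{q} and \eqref{peetre},
\[
|u_a(c)|\le N\bigl(|u_a(b)|+|u_a'(b)|\bigr),\qquad\|u_a'\|_{s,a}\le N\kappa+2N^3\kappa^2\le N_2\kappa^2 .
\]
Writing $\Ex'$ for the expectation over the copy, we obtain
\[
D_{ac}^s|u_a(c)|\ \one\{a,c\text{ are $N$-regular}\}\le C_N\sum_{b:\,|z_b-z_c|\le N}\Bigl(Y_{ab}^{N_2}+\Ex'\,(Y_{ab}^{N_2})'\Bigr).
\]
The two terms in the parentheses have the same expectation, and each $b$ occurs for at most $C_N$ modes $c$. Lemma \ref{count} now gives, for every $a$,
\[
\Ex_0\sum_{z_c\in Q_{KR}}D_{ac}^s\,|G_{ac}(\lambda+i\eta_R)|\ \one\{a,c\text{ are $N$-regular}\}\le C_N\kappa^5\le C_NR^{3s/8}.
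\]
We sum over $a$ and use $D_{ac}\ge R/K$ on $\mathcal P_R$. By Markov's inequality, the pairs of $N$-regular modes contribute at most
\[
C_N\,R^3\cdot R^{3s/8}\cdot R^{-s}\cdot R^{3+s/2}=C_NR^{6-s/8}
\]
to $\Ex\,n_R(\lambda)$. The other pairs contribute at most $C\vartheta_NR^6$, where $\vartheta_N$ is the density of the modes which are not $N$-regular and $C$ does not depend on $N$. By Lemma \ref{regular} and (E2), $\vartheta_N\to0$. We let $R\to\infty$ and then $N\to\infty$.
\end{proof}

\section{Non-existence of tunable modes}\label{sec4}

\begin{proposition}\label{none}
In both cases (A) and (B), for almost every $\lambda\in\R$, there is almost surely no tunable mode.
\end{proposition}

\begin{proof}
Let $S$ be the set of generic $\lambda$ at which a tunable mode exists with positive probability. Suppose that $S$ has positive Lebesgue measure. Choose $\theta>0$ such that
\begin{equation}\label{theta}
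(1-2\theta)(3+s/2)>3 .
\end{equation}
Taking $\zeta$ just above a density point of $S$, we can arrange that $P_\zeta(S)\ge1-\theta$. This point $\zeta$ is fixed from now on.

We apply Proposition \ref{lower} with $\mathcal K=\zeta+i[0,1]$. On $\Omega_R$, at least $cR^6$ pairs $(a,b)\in\mathcal P_R$ satisfy $|G_{ab}(\zeta+i\eta_R)|\ge cR^{-3}$. For each of them, and for $R$ large, we claim that
\begin{equation}\label{claim}
P_\zeta\bigl\{\lambda\in S:\ |G_{ab}(\lambda+i\eta_R)|>R^{-3-s/2}\bigr\}\ge\theta .
\end{equation}
Otherwise we would have $|G_{ab}(\lambda+i\eta_R)|\le R^{-3-s/2}$ on a set of harmonic measure at least $1-2\theta$. Then \eqref{twoconst} would give $|G_{ab}(\zeta+i\eta_R)|\le CR^{-(1-2\theta)(3+s/2)}$. By \eqref{theta}, this is less than $cR^{-3}$ for large $R$.

Summing \eqref{claim} over the pairs and taking expectations, we get
\[
\int_SR^{-6}\,\Ex\,n_R(\lambda)\,P_\zeta(d\lambda)\ge c\,\theta\,\Prob(\Omega_R).
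\]
The integrand is bounded, and it tends to $0$ at every point of $S$ by Proposition \ref{upper}. This contradicts the dominated convergence theorem.
\end{proof}

\section{End of the proof of Theorem \ref{main}}\label{sec5}

By monotonicity in $s$, it is enough to treat a fixed $s\in(0,1]$. We also fix a label $a$. Let $H^\circ$ be the operator obtained by replacing $v_a$ with $0$. For $\eta>0$, the quantities $\psi_a$ and $\sigma_a$ are defined at every $\lambda$. Let $\mathcal Z$ be the set of $\lambda\in\R$ for which at least one of the following holds:
\begin{itemize}
\item[(a)] $\sigma_a$, or some entry of $\psi_a$, has no finite limit as $\eta\to0$;
\item[(b)] $\sigma_a^0\in\mathcal L$, and either $\psi_a\in\ell^2_s$ at $\eta=0$ or $\|\psi_a\|_{s,a}=O(\eta^{-s/40})$ as $\eta\to0$;
\item[(c)] $\lambda$ is an eigenvalue of $H^\circ$;
\item[(d)] $\sup_{0<\eta\le1}\sup_bD_{ab}^{-4}|\psi_a(b)|=\infty$.
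\end{itemize}

\begin{lemma}\label{Z}
Almost surely, $\mu_a(\mathcal Z)=0$.
\end{lemma}

\begin{proof}
We first check that $\mathcal Z$ has Lebesgue measure zero almost surely. For (a) this is Lemma \ref{boundary}, and the set in (c) is countable. At a generic $\lambda$, condition (b) means that $a$ is tunable in case (A) or in case (B). So Proposition \ref{none} and Fubini's theorem apply to it.

For (d), we note that $G_{ba}$ is the Cauchy transform of a measure of total variation at most $1$. The weak type maximal inequality (see \cite{St}) gives
\[
\bigl|\{\lambda:\ \sup_{\eta>0}|G_{ba}(\lambda+i\eta)|>D_{ab}^4\}\bigr|\le CD_{ab}^{-4},
\]
which is summable over $b$. We conclude by the Borel--Cantelli lemma, since $\inf_{0<\eta\le1}|G_{aa}(\lambda+i\eta)|>0$ for almost every $\lambda$.

The set $\mathcal Z$ does not depend on $v_a$. With all the other variables fixed, the spectral averaging formula of \cite{SW} states that $\int_\R\mu_a(\mathcal Z)\,dv_a=|\mathcal Z|=0$. As $v_a$ has a density, the lemma follows.
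\end{proof}

From now on we work on the almost sure event where, for every $a$, the conclusion of Lemma \ref{Z} holds and $v_a\in\mathcal L\setminus\{0\}$.

\paragraph{Proof of part 1.}
Suppose that $H\psi=\lambda\psi$ with $0\ne\psi\in\ell^2_s$. Choose $a$ with $\psi(a)\ne0$, and normalize so that $\psi(a)=1$. Then $\mu_a(\{\lambda\})>0$, so $\lambda\notin\mathcal Z$. In particular, $\lambda$ is not an eigenvalue of $H^\circ$. Since $(H^\circ-\lambda)\psi=-v_ae_a$, the spectral theorem gives
\[
-v_a(H^\circ-\lambda-i\eta)^{-1}e_a=\psi+i\eta(H^\circ-\lambda-i\eta)^{-1}\psi\longrightarrow\psi\qquad\text{as }\eta\to0 .
\]
We may compute $\psi_a$ and $\sigma_a$ with $H^\circ$ in place of $H$. This shows that $\psi_a=\psi$ at $\eta=0$ and that $\sigma_a^0=v_a\in\mathcal L$. So (b) holds, which contradicts $\lambda\notin\mathcal Z$.

\paragraph{Proof of part 2.}
Let $F$ be a finite set of modes, and let $\phi_\lambda$ be the projection of $\phi$ on $\ker(H-\lambda)$. By Wiener's theorem,
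\[
\lim_{\tau\to\infty}\frac1\tau\int_0^\tau\|\one_Fe^{-itH}\phi\|_{s,a}^2\,dt=\sum_\lambda\|\one_F\phi_\lambda\|_{s,a}^2 .
\]
If some $\phi_\lambda$ is nonzero, part 1 shows that the right hand side is unbounded as $F$ grows. If all of them vanish, the averaged mass in every finite set tends to $0$, while the total mass is conserved. In both cases the averaged moment tends to infinity.

\paragraph{Proof of part 3.}
We claim that, for $\mu_a$-almost every $\lambda$,
\begin{equation}\label{notslow}
\limsup_{\eta\to0}\ \eta^{s/40}\,\|\psi_a\|_{s,a}=\infty .
\end{equation}
We may assume that $\lambda\notin\mathcal Z$. If $\sigma_a^0=v_a$, then \eqref{notslow} follows from the failure of (b). If $\sigma^0_a\neq v_a$, then $G_{aa}(\lambda+i0)$ is finite. We have $\liminf_{\eta\to0}\Im G_{aa}(\lambda+i\eta)>0$ for $\mu_a$-almost every $\lambda$. Hence $\|\psi_a\|_2^2=\Im G_{aa}/(\eta|G_{aa}|^2)\ge c_\lambda/\eta$ for small $\eta$, and \eqref{notslow} holds again.

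Put $m(\lambda+i\eta):=\|u_a\|_{s,a}/\|u_a\|_2=\|\psi_a\|_{s,a}/\|\psi_a\|_2\in[1,\infty]$. Since (d) fails, there is a finite random constant $C_\lambda$ such that
\[
\|\psi_a\|_2^2\le C_\lambda L^{11}+L^{-2s}\|\psi_a\|_{s,a}^2\qquad\text{for all }L\ge1 .
\]
If $m<\infty$, we choose $L^{2s}=2m^2$ and obtain $\|\psi_a\|_{s,a}\le C_\lambda'\,m^{7/s}$. So \eqref{notslow} implies
\begin{equation}\label{mlarge}
\limsup_{\eta\to0}\ \eta^{s^2/140}\,m(\lambda+i\eta)^2=\infty\qquad\text{for $\mu_a$-almost every }\lambda .
\end{equation}

Suppose that $M_{s,a,J}(\eta)=O(\eta^{-s^2/150})$ as $\eta\to0$. Choose a compact interval $J'\subset J$ with $\mu_a(J')>0$. Let $y_n:=2^{-n}$, and let $m_n(\lambda)$ be the supremum of $m(\lambda+i\eta)$ over $y_n/2\le\eta\le y_n$. The function $h(\zeta):=\|G(\zeta)e_a\|_{s,a}^2$ is a sum of squared moduli of analytic functions, so it satisfies the sub-mean value inequality. For these values of $\eta$, we thus have
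\[
h(\lambda+i\eta)\le\frac C{y_n^2}\int_{y_n/4}^{2y_n}\int_{|x-\lambda|\le y_n/4}h(x+iy)\,dx\,dy,\qquad
\|u_a\|_2^2\ge\frac{\mu_a([\lambda-y_n,\lambda+y_n])}{2y_n^2}.
\]
For every $x$,
\[
\int_{|\lambda-x|\le y_n/4}\frac{d\mu_a(\lambda)}{\mu_a([\lambda-y_n,\lambda+y_n])}\le1 .
\]
By Fubini's theorem we get, for large $n$,
\[
\int_{J'}m_n^2\,d\mu_a\le C\int_{y_n/4}^{2y_n}M_{s,a,J}(y)\,\frac{dy}y=O\bigl(y_n^{-s^2/150}\bigr).
\]
It follows that $y_n^{s^2/140}m_n(\lambda)^2\to0$ for $\mu_a$-almost every $\lambda\in J'$. This contradicts \eqref{mlarge}.

\paragraph{Proof of part 4.}
Let $\psi$ be a unit vector with $\|\psi\|_{s,a}\le N$. At least half of its mass lies within a distance $C_N$ of $z_a$. So there are constants $c_N>0$ and $N'$, and a mode $b$, such that
\begin{equation}\label{center}
|\psi(b)|^2\ge c_N,\qquad\|\psi\|_{s,b}\le N' .
\end{equation}
By Bessel's inequality, one mode $b$ can play this role for at most $1/c_N$ orthonormal vectors.

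Let $\mathcal G_L$ be the set of modes $b$ for which there are a unit vector $\psi$ satisfying \eqref{center} and a real number $\lambda$ such that $(H-\lambda)\psi$ vanishes on the modes within distance $L$ of $z_b$. These sets are covariant and decrease with $L$. Suppose that $b$ belongs to all of them. The corresponding numbers $\lambda$ are bounded, because $|\lambda-v_b|\,|\psi(b)|\le\|T\|$. The corresponding vectors are bounded in $\ell^2_s$, which embeds compactly in $\ell^2$. A subsequence therefore converges to an eigenfunction of $H$ in $\ell^2_s$. By part 1, this has probability zero. By (E2), the density $\vartheta_L$ of $\mathcal G_L$ tends to $0$.

Finally, let $\psi$ be a normalized eigenvector of $H_R$, extended by zero, which satisfies \eqref{center}. Then either $b\in\mathcal G_L$, or $z_b$ is within distance $L$ of $\partial Q_R$. Hence, for $1\le L\le R$,
\[
\Ex\,\mathcal N_R\le C_N\bigl(\vartheta_LR^3+LR^2\bigr).
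\]
We divide by $R^3$, let $R\to\infty$ and then $L\to\infty$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
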